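# The image of the period map for Gushel–Mukai varieties and Debarre–Voisin fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that the periods of smooth Gushel–Mukai fourfolds fill the whole complement of the Heegner divisors of discriminant 2, 4 and 8. We determine the indeterminacy locus of O'Grady's period map for double EPW sextics, and the image of the locus with simple singularities. We also determine the image of the period map for smooth Debarre–Voisin fourfolds. As an application, we classify the maximally algebraic Gushel–Mukai fourfolds without an associated K3 surface.

## 1. Introduction

We work over $\mathbb C$. Root lattices are positive definite, $U$ is the hyperbolic plane, and we reverse the sign of the Beauville–Bogomolov form. Let $\Lambda$ be an even lattice of signature $(n,2)$ with a summand $U^2$. Let $\widetilde O(\Lambda)$ be the group of isometries acting trivially on $\Lambda^*/\Lambda$, and put
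$$\mathscr D_\Lambda=\widetilde O(\Lambda)\backslash\{[\omega]\in\mathbb P(\Lambda_{\mathbb C}):\omega^2=0,\ \omega\cdot\bar\omega<0\}.$$
This is an irreducible, normal, $\mathbb Q$-factorial, quasi-projective variety.

Laza [La2] and Looijenga [Lo2] determined which points of the relevant period space come from smooth cubic fourfolds. We solve the same problem for two other families.

### 1.1. EPW sextics and Gushel–Mukai varieties

Let $V=\mathbb C^6$, and let $\mathrm{LG}$ be the Grassmannian of subspaces $A\subset\bigwedge^3V$ that are Lagrangian for the wedge product. Those $A$ containing $\bigwedge^3W$ for some 3-dimensional $W\subset V$ form a prime divisor $\Sigma$. Put
$$\mathfrak M=\mathrm{LG}/\!/\mathrm{PGL}(V),\qquad \mathfrak M^\circ=(\mathrm{LG}\setminus\Sigma)/\mathrm{PGL}(V).$$
All points outside $\Sigma$ are stable [O2, Cor. 2.5.1]. A general $A$ defines a hyperkähler fourfold $X_A$, its double EPW sextic. This gives a birational period map $\mathfrak p:\mathfrak M\dashrightarrow\mathscr D^*$ to the Baily–Borel compactification of $\mathscr D=\mathscr D_\Lambda$, where
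$$\Lambda=E_8^2\oplus U^2\oplus\langle2\rangle^2 .$$

Call $x\in\Lambda$ *forbidden* if $x^2=2$, or if $x^2=4$ and $x\cdot\Lambda\subset2\mathbb Z$. The hyperplanes orthogonal to forbidden vectors define four prime divisors $D_2',D_2'',D_4,D_8\subset\mathscr D$. In [O1] they are called $\mathbb S_2',\mathbb S_2'',\mathbb S_4,\mathbb S_2^\star$.

If $\bigwedge^3W\subset A$, there is a determinantal subscheme $C_{W,A}\subset\mathbb P(W)$, recalled in §4. It is either a sextic curve or the whole plane. Call it *bad* if it is the whole plane or lies in the indeterminacy locus of the compactified period map of plane sextics. Represent points of $\mathfrak M$ by semistable Lagrangians with closed orbit. Following [O1, Def. 1.1], let

- $\mathfrak M^{ADE}$ be the open set where every $C_{W,A}$ is a sextic with simple singularities;
- $\mathfrak I$ be the closed set where some $C_{W,A}$ is bad.

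**Previous results.** O'Grady proved the following.

**(F1)** [O1, Thm. 1.3] The map $\mathfrak p$ restricts to an open embedding $\mathfrak M^\circ\hookrightarrow\mathscr D\setminus(D_2'\cup D_2''\cup D_4\cup D_8)$.

**(F2)** [O1, Thm. 1.2] The map $\mathfrak p$ is regular outside $\mathfrak I$. For $x\notin\mathfrak I$, one has $\mathfrak p(x)\in\mathscr D$ if and only if $x\in\mathfrak M^{ADE}$.

A Gushel–Mukai (GM) $n$-fold, $3\le n\le 6$, is a smooth Fano variety of Picard number 1, index $n-2$ and degree 10. For $n=4,6$, Debarre and Kuznetsov showed that the period map of GM $n$-folds is a surjection onto $\mathfrak M^\circ$ followed by $\mathfrak p$ [DK1, DK2]. By Debarre–Iliev–Manivel [DIM, Thm. 8.1] and duality, the image meets every Heegner divisor other than the four above.

The embedding in (F1) has been conjectured to be surjective. See [DIM, Question 9.1] and Debarre's survey [De], whose 2025 update still records this as a conjecture.

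**Theorem A.**

1. The map $\mathfrak p$ restricts to an isomorphism $\mathfrak M^\circ\cong\mathscr D\setminus(D_2'\cup D_2''\cup D_4\cup D_8)$.
2. The indeterminacy locus of $\mathfrak p$ is exactly $\mathfrak I$.
3. The map $\mathfrak p$ restricts to an isomorphism $\mathfrak M^{ADE}\cong\mathscr D\setminus(D_2'\cup D_2''\cup D_4)$.

**Corollary 1.1.**

1. A point of $\mathscr D$ is the period of a GM fourfold if and only if it is orthogonal to no forbidden vector. The same holds for GM sixfolds.
2. A hyperkähler fourfold of $K3^{[2]}$-type with a polarization of degree 2 is a double EPW sextic if and only if its period is not in $D_4$.

### 1.2. Debarre–Voisin fourfolds

A trivector $\sigma\in\bigwedge^3(\mathbb C^{10})^\vee$ defines $X_\sigma=\{E\in\mathrm{Gr}(6,10):\sigma|_E=0\}$. When smooth of dimension 4, this is a polarized hyperkähler fourfold [DV]. Let $\mathfrak M_{DV}^\circ$ be the GIT quotient of the set of such $[\sigma]$. The period space is $\mathscr D_{DV}=\mathscr D_{\Lambda'}$, where $\Lambda'$ has signature $(20,2)$, a summand $U^2$, and discriminant group $\mathbb Z/11$. Write $H_d$ for its Heegner divisor of discriminant $d$.

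Debarre–Han–O'Grady–Voisin [DHOV] showed that the period map misses $H_2,H_6,H_{10},H_{18}$, and Oberdieck [Ob] added $H_8$. It also misses $H_{22}$ [DM, Thm. 6.1]. Song [So, Cor. 6.5] showed that it meets all other Heegner divisors. These results leave open whether it misses anything else.

**Theorem B.** The period map is an isomorphism
$$\mathfrak M^\circ_{DV}\cong\mathscr D_{DV}\setminus(H_2\cup H_6\cup H_8\cup H_{10}\cup H_{18}\cup H_{22}).$$

### 1.3. Maximally algebraic GM fourfolds

The vanishing cohomology of a GM fourfold $X$ is isometric to $\Lambda$. Let $N\subset\Lambda$ be its lattice of Hodge classes, and put $T=N^\perp$ and $\rho=\operatorname{rank}N$. Following Laza [La1], define the *algebraicity index*
$$\kappa=2^\rho/|\det T|.$$
As in [La1], say that $X$ *has an associated K3 surface* if $T$ embeds primitively in $E_8^2\oplus U^3$. For cubic fourfolds without one, Laza proved that $\kappa\le1$, and that equality forces $N\cong E_6(2)$ and an Eckardt point.

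A symplectic form on $V$ gives a decomposition $\bigwedge^3V=\bigwedge^3_0V\oplus V$ into subspaces of dimensions 14 and 6. Call $A$ *split* if, for some symplectic form, it is the sum of Lagrangian subspaces of these two summands.

**Theorem C.** A GM fourfold without an associated K3 surface has $\rho\le10$ and $\kappa\le\frac12$, and each bound is attained. If $\kappa=\frac12$ for such a fourfold, then $N\cong E_7(2)$ and its Lagrangian is split.

The split Lagrangians form an irreducible closed subvariety of $\mathfrak M^\circ$ of dimension 13. A GM fourfold over a very general point of this subvariety has $\kappa=\frac12$ and no associated K3 surface.

### 1.4. Method

The idea behind Theorem C comes from [La1]. One turns a geometric question into a comparison between a rank and the size of a discriminant group, and then exploits the rigidity of the extremal case. In §5 we apply this to individual fourfolds, as Laza does.

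In §2 a similar comparison appears for the period space itself, where the inequality comes from modular forms. The rank of the class group of $\mathscr D_\Lambda$ is at most $|(\Lambda^*/\Lambda)/{\pm1}|$. In both of our families the divisors known to be missing already attain this bound, so nothing else can be missing.

The link between boundary divisors and Picard ranks has been used in the opposite direction, to compute Picard groups of moduli of K3 surfaces [GLT]. Picard ranks for the series of lattices containing $\Lambda$ are studied in [LO]. Modularity is used in [Ob] to detect missing Heegner divisors. A conditional analogue of Theorem B for another family appears in [PRRS].

## 2. How many divisors can be missing

In this section $\Lambda$ is any even lattice of signature $(n,2)$ with a summand $U^2$, and $3\le n\le21$. Put
$$a(\Lambda)=|(\Lambda^*/\Lambda)/{\pm1}|.$$

Let $\gamma\in\Lambda^*/\Lambda$ and let $m\in\gamma^2/2+\mathbb Z$ be positive. The sum of the hyperplanes $x^\perp$, over all $x\in\Lambda+\gamma$ with $x^2=2m$, is the pullback of a $\mathbb Q$-divisor on $\mathscr D_\Lambda$. Denote its class by
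$$H(m,\gamma)\in \mathrm{Cl}(\mathscr D_\Lambda)_{\mathbb Q}=\mathrm{Pic}(\mathscr D_\Lambda)_{\mathbb Q}.$$
Let $H(0,0)$ be minus the class of the Hodge bundle, and let $H(0,\gamma)=0$ for $\gamma\ne0$. Note that $H(m,\gamma)=H(m,-\gamma)$. We use two theorems.

**Modularity** (Borcherds [Bo], with McGraw [Mc]). For every linear form $\varphi$ on $\mathrm{Pic}(\mathscr D_\Lambda)_{\mathbb Q}$, the series
$$F_\varphi=\sum_{\gamma}\sum_{m\ge0}\varphi(H(m,\gamma))\,q^m\,\mathbf e_\gamma$$
is a holomorphic modular form of weight $1+n/2$ for the Weil representation of $\mathrm{Mp}_2(\mathbb Z)$ on $\mathbb C[\Lambda^*/\Lambda]$.

**Generation** (Bergeron–Li–Millson–Moeglin [BLMM]). The classes $H(m,\gamma)$ span $\mathrm{Pic}(\mathscr D_\Lambda)_{\mathbb Q}$.

**Lemma 2.1.** $\dim\mathrm{Cl}(\mathscr D_\Lambda)_{\mathbb Q}\le a(\Lambda)$.

*Proof.* Let $m_\gamma\in[0,1)$ be congruent to $\gamma^2/2$ modulo $\mathbb Z$. There are at most $a(\Lambda)$ distinct classes $H(m_\gamma,\gamma)$. We show that they span.

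Suppose that $\varphi$ kills all of them. Then $F_\varphi=O(q)$. The form $\eta^{24}=q+\cdots$ has no zero on the upper half-plane, so $F_\varphi/\eta^{24}$ is a holomorphic modular form of weight $n/2-11<0$. The Weil representation has finite image, so this form is zero. Thus $\varphi$ kills every $H(m,\gamma)$, and $\varphi=0$. ∎

**Proposition 2.2.** Let $\mathcal U\subset\mathscr D_\Lambda$ be a nonempty affine open subset with $\mathcal O(\mathcal U)^\times=\mathbb C^\times$. Suppose that $\mathcal U$ is disjoint from $a(\Lambda)$ distinct prime divisors. Then $\mathcal U$ is exactly their complement, and their classes form a basis of $\mathrm{Cl}(\mathscr D_\Lambda)_{\mathbb Q}$.

*Proof.* The complement of a dense affine open subset of a separated variety has pure codimension one [EGA, 21.12.7]. Let $E_1,\dots,E_r$ be the components of $\mathscr D_\Lambda\setminus\mathcal U$.

If $\sum n_iE_i=\operatorname{div}(f)$, then $f$ is a unit on $\mathcal U$. So $f$ is constant and all $n_i$ vanish. Hence the $E_i$ are linearly independent in $\mathrm{Cl}(\mathscr D_\Lambda)_{\mathbb Q}$, and $r\le a(\Lambda)$ by Lemma 2.1. The given divisors are among the $E_i$, so they are all of them. ∎

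**Lemma 2.3.** Let a semisimple group $G$ act on a smooth projective variety $P$ with $\mathrm{Pic}(P)=\mathbb Z$. Let $E\subset P$ be an invariant prime divisor. Then $(P\setminus E)/\!/G$ is normal and affine, and its units are constant.

*Proof.* The divisor $E$ is ample, so $P\setminus E$ and its quotient are normal and affine. A unit on the quotient gives a rational function on $P$ with divisor $kE$. Ampleness forces $k=0$, so the function is constant. ∎

## 3. The images of the period maps

**Proof of Theorem A(1).** Here $\Lambda^*/\Lambda=(\mathbb Z/2)^2$, so $a(\Lambda)=4$. By (F1) and Lemma 2.3, the set $\mathfrak p(\mathfrak M^\circ)$ is an affine open subset of $\mathscr D$ with constant units. It is disjoint from the four prime divisors $D_2',D_2'',D_4,D_8$. Apply Proposition 2.2. ∎

**Proof of Corollary 1.1.** Part (1) follows from Theorem A(1) and the theorem of Debarre and Kuznetsov quoted in §1.1.

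For (2), the Torelli theorem and [DM, Thm. 6.1, Ex. 6.3] identify the moduli space of these polarized fourfolds with
$$\mathscr D\setminus(D_2'\cup D_2''\cup D_8\cup D_{10}'').$$
Here $D_{10}''$ is a prime divisor defined by a vector of square 10. The variety $X_A$ is a smooth hyperkähler fourfold exactly when $A\notin\Sigma\cup\Delta$, for a certain prime divisor $\Delta\subset\mathrm{LG}$ [O1, §1].

By Theorem A(1), the preimage of $D''_{10}$ in $\mathfrak M^\circ$ is a nonempty divisor. It lies in the image of $\Delta\setminus\Sigma$, which is irreducible, so it equals that image. Therefore the periods of smooth double EPW sextics fill the complement of $D_2'\cup D_2''\cup D_4\cup D_8\cup D_{10}''$. ∎

**Proof of Theorem B.** We use three facts.

- The variety $X_\sigma$ is smooth of dimension 4 exactly when $[\sigma]$ lies outside an irreducible hypersurface, the projective dual of $\mathrm{Gr}(3,10)$ [BS].
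- For such $\sigma$, every small polarized deformation of $X_\sigma$ is induced by a deformation of $\sigma$ [DV, Lemma 4.6].
- The period map $f:\mathfrak M_{DV}^\circ\to\mathscr D_{DV}$ is a birational morphism [O4].

By the second fact and the local Torelli theorem, the period map on the set of these $[\sigma]$ is open in the analytic topology. Hence $f$ is open.

If two distinct points had the same image under $f$, disjoint neighbourhoods of them would have open images that overlap. This contradicts birationality. So $f$ is injective, and it is an open immersion by Zariski's main theorem.

By the first fact and Lemma 2.3, the image is affine with constant units. By the results quoted in §1.2, it is disjoint from the six listed divisors. Since $a(\Lambda')=|(\mathbb Z/11)/{\pm1}|=6$, Proposition 2.2 applies. ∎

For cubic fourfolds the bound is $|(\mathbb Z/3)/{\pm1}|=2$. Given Voisin's Torelli theorem and the two divisors known to be missing, the same argument recovers the theorem of Laza and Looijenga on smooth cubics.

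## 4. The period map on the GIT quotient

### 4.1. The indeterminacy locus

Fix a 3-dimensional subspace $W\subset V$. Let $\mathcal F^*$ be the Baily–Borel compactification of the period space of K3 surfaces of degree 2, and let
$$\Pi:|\mathcal O_{\mathbb P(W)}(6)|\dashrightarrow\mathcal F^*$$
be the period map. It is regular at every semistable sextic that is not GIT-equivalent to a triple conic [Sh; Lo1, §8]. We need one more result of O'Grady, summarized in the introduction of [O1].

**(F3)** The periods of general points of $\Sigma$ are dense in the closure $\overline D_8\subset\mathscr D^*$. There is a finite morphism $\nu$ from the normalization of $\overline D_8$ to $\mathcal F^*$ which, for general $A\supset\bigwedge^3W$, sends the period of $A$ to $\Pi(C_{W,A})$.

Let $\Sigma_W=\{A:\bigwedge^3W\subset A\}$. This is the Lagrangian Grassmannian of the 18-dimensional symplectic space $\mathcal E=(\bigwedge^3W)^\perp/\bigwedge^3W$. It is smooth of Picard number one, and its $\mathrm{PGL}(V)$-translates cover $\Sigma$.

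For $[w]\in\mathbb P(W)$, put $G_w=(w\wedge\bigwedge^2V)/\bigwedge^3W\subset\mathcal E$. By definition [O2], $C_{W,A}$ is the zero scheme of the determinant $f_A$ of the pairing between $G_w$ and $A/\bigwedge^3W$. Thus $A\mapsto f_A$ is a section of $\mathcal O_{\Sigma_W}(1)\otimes\mathrm{Sym}^6W^\vee$.

**Lemma 4.1.** The closed set $B=\{A\in\Sigma_W: C_{W,A}\text{ is bad}\}$ has codimension at least 2.

*Proof.* Every nonzero effective divisor on $\Sigma_W$ is ample. It therefore suffices to find a complete curve disjoint from $B$.

Write $V=W\oplus W'$. Then $\mathcal E=P\oplus P^\vee$, where $P=W\otimes\bigwedge^2W'$ and $P^\vee=\bigwedge^2W\otimes W'$. With $P_w=w\otimes\bigwedge^2W'$, we have $G_w=P_w\oplus\operatorname{Ann}(P_w)$. Hence the graph of a symmetric form $b$ on $P$ meets $G_w$ nontrivially exactly when $b|_{P_w}$ is degenerate.

Identify $P$ with $W^{\oplus3}$. Choose general quadratic forms $q_1,q_2,q_3$ and a general linear form $l$ on $W$, and put
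$$b_t=(q_1+tl^2)\oplus q_2\oplus q_3 .$$
Since $b_t-b_0$ is $t$ times a form of rank one, the graphs of the $b_t$ close up to a line in $\Sigma_W$. On this line $f_A$ is a form of bidegree $(1,6)$ in $((s:t),w)$. Over $s\ne0$ it has the same zero set as the reduced form
$$(sq_1+tl^2)\,q_2q_3 .$$
The two forms have the same bidegree, so they are proportional.

Suppose $s\neq0$. The conic $sq_1+tl^2$ has rank at least 2 and differs from $q_2$ and $q_3$. If it is singular, its vertex is the pole of $l$ with respect to $q_1$, which does not lie on $q_2q_3=0$. The sextic is therefore reduced, with points of multiplicity at most 3. Every triple point lies on $q_2=q_3=0$, so it has at least two distinct tangents. All singularities are thus of type $A_k$ or $D_k$, and $\Pi$ is regular at this sextic.

For $s=0$ the sextic is $l^2q_2q_3$. Take $l=x_0$. The one-parameter subgroup with weights $\pm(2,-1,-1)$ degenerates it to $x_0^2\,g(x_1,x_2)$, where $g$ is a quartic with distinct roots. By [Sh, Thm. 2.4], this limit is semistable with closed orbit, and that orbit is not the orbit of the triple conic. So $\Pi$ is regular here too. ∎

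**Proof of Theorem A(2).** We use a standard fact. Suppose a rational map from a smooth variety to projective space is given by sections whose common zero set has codimension at least 2. Then that set is exactly its indeterminacy locus.

Embed $\mathcal F^*$ in a projective space and write $\Pi=(I_0:\dots:I_k)$, where the $I_j$ are homogeneous polynomials without common factor. Their common zero set is the indeterminacy locus of $\Pi$. Hence the sections $I_j(f_A)$ on $\Sigma_W$ have common zero set $B$. By Lemma 4.1, $B$ is exactly the indeterminacy locus of
$$\pi_W:\Sigma_W\dashrightarrow\mathcal F^*,\qquad A\mapsto\Pi(C_{W,A}).$$

Now let $x\in\mathfrak I$. It is represented by a semistable $A_0$ that lies in $B$ for some $W$. Suppose that $\mathfrak p$ is regular at $x$. Then the period map is regular on a neighbourhood $O$ of $A_0$ in $\Sigma_W$. By (F3) it maps $O$ dominantly to $\overline D_8$. Since $O$ is normal, this map lifts to the normalization of $\overline D_8$.

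Composing the lift with $\nu$ gives a morphism $O\to\mathcal F^*$ that agrees generically with $\pi_W$. This contradicts $A_0\in B$. So $\mathfrak I$ is contained in the indeterminacy locus, and (F2) gives the opposite inclusion. ∎

### 4.2. The locus with simple singularities

**Proof of Theorem A(3).** Put $Y=\mathscr D\setminus(D_2'\cup D_2''\cup D_4)$. By part (1), $\mathfrak p$ identifies $\mathfrak M^\circ$ with $Y\setminus D_8$. By (F3), it sends the generic point of the prime divisor $\mathfrak M\setminus\mathfrak M^\circ$ to that of $D_8$. The local rings at these points are discrete valuation rings of the same field, one dominating the other, so they coincide.

Thus the normal varieties $\mathfrak M$ and $Y$ are isomorphic outside subsets of codimension at least 2. By Proposition 2.2, the space $\mathrm{Cl}(\mathfrak M)_{\mathbb Q}=\mathrm{Cl}(Y)_{\mathbb Q}$ has dimension $4-3=1$.

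Let $L$ be a nonzero effective very ample divisor on $Y$, and let $L'$ be its transform on $\mathfrak M$. Since $\mathfrak M$ is projective with class group of rank one, some positive multiple $mL'$ is very ample. We have $H^0(Y,mL)=H^0(\mathfrak M,mL')$. These sections embed $\mathfrak M$ as a closed subvariety of a projective space. They embed $Y$ as a locally closed subvariety with the same closure. Hence $\mathfrak p^{-1}$ extends to an open immersion $j:Y\to\mathfrak M$, whose complement has codimension at least 2.

On $j(Y)$ the map $\mathfrak p$ is regular with values in $\mathscr D$. Part (2) and (F2) give $j(Y)\subset\mathfrak M^{ADE}$.

Conversely, $\mathfrak p:\mathfrak M^{ADE}\to\mathscr D$ is a dominant morphism by (F2). The preimage of the $\mathbb Q$-Cartier divisor $D_2'+D_2''+D_4$ is either empty or of pure codimension one. It is disjoint from $j(Y)$, so it is empty. Therefore $j\circ\mathfrak p$ is defined on $\mathfrak M^{ADE}$ and is the identity there. Thus $\mathfrak M^{ADE}=j(Y)$. ∎

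## 5. Proof of Theorem C

Embed $\Lambda$ primitively in the unimodular lattice $\widetilde\Lambda=E_8^2\oplus U^4$. Its orthogonal complement has an orthogonal basis $\lambda_1,\lambda_2$ with $\lambda_i^2=-2$. The group $\widetilde O(\Lambda)$ is the stabilizer of $\lambda_1$ and $\lambda_2$ in $O(\widetilde\Lambda)$.

Let $\widetilde N$ be the orthogonal complement of $T$ in $\widetilde\Lambda$. It has signature $(\rho,2)$, and $|\det\widetilde N|=|\det T|$. Put $Q(v)=v^2/2$. For a prime $p$, let $R_p$ be the radical of the bilinear form on $\widetilde N/p\widetilde N$. Call $p$ *obstructing* if every zero of $Q$ on $\widetilde N/p\widetilde N$ lies in $R_p$.

**Lemma 5.1.** $X$ has an associated K3 surface if and only if no prime is obstructing.

*Proof.* Suppose that $T$ embeds primitively in $E_8^2\oplus U^3$, with complement $K$. Then $K\oplus U$ and $\widetilde N$ have the same signature and discriminant form, so they are in the same genus [Ni, Cor. 1.9.4]. The summand $U$ shows that no prime is obstructing.

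Conversely, suppose that no prime is obstructing. Then $\rho\ge1$, since otherwise 3 is obstructing. By Hensel's lemma, $\widetilde N\otimes\mathbb Z_p\cong U\oplus K_p$ for every $p$. By Hasse–Minkowski, $\widetilde N_{\mathbb Q}\cong U_{\mathbb Q}\oplus K_{\mathbb Q}$ for some rational quadratic space $K_{\mathbb Q}$.

By Witt cancellation, $K_{\mathbb Q}$ contains a lattice $K$ whose localizations are isomorphic to the $K_p$. This lattice is even, has signature $(\rho-1,1)$, and has discriminant form opposite to that of $T$. Gluing $K$ and $T$ gives the even unimodular lattice of signature $(19,3)$. ∎

### Step 1: the bound on $\rho$

If $\rho\ge11$, then $T$ has rank at most 11 and embeds primitively in $E_8^2\oplus U^3$ [Ni, Thm. 1.12.4]. This is the argument of [La1].

For sharpness, embed $N=E_8(2)\oplus\langle4\rangle^2$ primitively in $E_8^2\oplus U^2\subset\Lambda$. Use the diagonal in $E_8^2$ and a primitive vector of square 4 in each copy of $U$. This $N$ has no vector of square 2, and each of its primitive vectors $x$ satisfies $x\cdot\Lambda=\mathbb Z$. So it has no forbidden vector.

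By Corollary 1.1, a very general period orthogonal to $N$ comes from a GM fourfold with $\rho=10$. All products in $\widetilde N=N\oplus\langle-2\rangle^2$ are even, so 2 is obstructing.

### Step 2: the bound on $\kappa$

Let $p$ be obstructing. A complement of $R_p$ is anisotropic, so $R_p$ has codimension at most 2. Hence $p^\rho$ divides $\det T$. This is Laza's comparison of $\rho$ with the length of the discriminant group.

*Suppose $p$ is odd.* If $\rho\ge2$, then $\kappa\le(2/3)^2<\frac12$. If $\rho=0$, then $\kappa=\frac14$. If $N=\mathbb Zx$, then $|\det T|$ is $x^2$ or $4x^2$. It is even and divisible by $p$, so $\kappa\le\frac13$.

*Suppose $p=2$.* The bilinear form modulo 2 is alternating, so $R_2$ has codimension 0 or 2. In codimension 0, $2^{\rho+2}$ divides $\det T$, and $\kappa\le\frac14$.

Assume that $R_2$ has codimension 2. Then $Q=1$ outside $R_2$, and consequently $Q=0$ on $R_2$. So $\lambda_1$ and $\lambda_2$ have nonzero images in the symplectic plane $S=(\widetilde N/2\widetilde N)/R_2$. These images are orthogonal, hence equal. Thus $v\cdot\lambda_1\equiv v\cdot\lambda_2\pmod 2$ for all $v\in\widetilde N$, and both parities occur. It follows that $N\oplus\langle\lambda_1,\lambda_2\rangle$ has index 2 in $\widetilde N$, and
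$$\widetilde N=(N\oplus\langle\lambda_1,\lambda_2\rangle)+\mathbb Zw,\qquad w=\tfrac12(c+\lambda_1+\lambda_2),\quad c\in N.\tag{5.1}$$
In particular $|\det T|=\det N$.

The image of $N$ in $S$ lies in the line spanned by $\lambda_1$. Hence $N=M(2)$ for a positive definite integral lattice $M$, whose form we write $(\ ,\ )$. Then
$$\kappa=1/\det M .$$
The lattice $M$ has three properties.

- It has no vector of norm 1, since $N$ has no forbidden vector.
- The vector $c$ is characteristic. Indeed, for $y\in N$, both $Q(y)=(y,y)$ and $y\cdot w=(y,c)$ are odd exactly when $y$ has nonzero image in $S$.
- We have $(c,c)\equiv6\pmod 8$, because $w\notin R_2$ and so $Q(w)=((c,c)-2)/4$ is odd.

In a positive definite unimodular lattice, the norm of a characteristic vector is congruent to the rank modulo 8. The only such lattices of rank at most 8 are $\mathbb Z^k$ and $E_8$. If $\det M=1$, then $\rho\le10$ forces $\rho=6$ and $M=\mathbb Z^6$, which has vectors of norm 1. Hence $\kappa\le\frac12$.

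Suppose $\det M=2$. Glue $M$ to $\mathbb Zr$, with $(r,r)=2$, to obtain a unimodular lattice $\widehat M$ in which $M=r^\perp$. The glue vector pairs oddly with $r$, so either $c$ or $c+r$ is characteristic in $\widehat M$. Thus $\rho+1\equiv6$ or $0\pmod 8$, and $\widehat M$ is $\mathbb Z^6$, $\mathbb Z^8$ or $E_8$. In the first two cases $r^\perp$ contains a vector of norm 1. Therefore $M=E_7$.

### Step 3: the extremal periods

The characteristic vectors of $E_7$ form two classes modulo $2E_7$, with norms congruent to 0 and 6 modulo 8. So $c$ is unique modulo $2N$, and the triple $(\widetilde N,\lambda_1,\lambda_2)$ is unique up to isomorphism.

Conversely, define $\widetilde N$ by (5.1), with $N=E_7(2)$ and this $c$. It is even of signature $(7,2)$, and $\langle\lambda_1,\lambda_2\rangle$ is primitive in it. By [Ni, Thm. 1.14.4], each of these two lattices has a primitive embedding in $\widetilde\Lambda$, unique up to isometry. We obtain a single $\widetilde O(\Lambda)$-orbit of sublattices $T\subset\Lambda$, of signature $(13,2)$.

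Such a $T$ has a summand $U$ [Ni, Cor. 1.13.5]. Reflection in a vector of square $-2$ in that summand exchanges the two components of the period domain of $T$. So the periods lying in $T_{\mathbb C}$ form an irreducible closed subvariety $Z\subset\mathscr D$ of dimension 13.

The lattice $N$ has no vector of square 2. Suppose that $x\in N$ is primitive and $x/2\in\Lambda^*$. Then $x/2$ is the projection of a vector of $\widetilde\Lambda$, and this vector lies in $\widetilde N$. By (5.1), $x\equiv c\pmod{2N}$, so $x^2\equiv12\pmod{16}$. Thus $N$ has no forbidden vector.

By Corollary 1.1, a very general point of $Z$ is the period of a GM fourfold with lattice $N$ and $\kappa=\frac12$. The lattice $\widetilde N$ is generated by $N$, $\lambda_1$ and $w$. The sublattice $N$ maps into $R_2$, and $Q$ is even on $N$. On $\lambda_1$, $w$ and $\lambda_1+w$, the form $Q$ is odd. So 2 is obstructing, and this fourfold has no associated K3 surface.

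### Step 4: the extremal Lagrangians

Let $Z^\circ\subset\mathfrak M^\circ$ be the preimage of $Z$. It is closed and irreducible of dimension 13. It remains to show that $Z^\circ$ is the locus of split Lagrangians.

Consider the primitive sublattice $N'=N+\mathbb Zw\subset\widetilde\Lambda$, which contains $\lambda_1+\lambda_2$. It has rank 8 and $|\det N'|=2^8$, and all its products are even. Hence $N'^*=\frac12N'$. The involution equal to $-1$ on $N'$ and $+1$ on $N'^\perp$ therefore preserves $\widetilde\Lambda$. It exchanges $\lambda_1$ and $-\lambda_2$. Its restriction $g$ to $\Lambda$ is $-1$ on $N$ and $+1$ on $T$, and $g\notin\widetilde O(\Lambda)$.

The nontrivial element of $O(\Lambda)/\widetilde O(\Lambda)\cong\mathbb Z/2$ corresponds under $\mathfrak p$ to the duality $A\mapsto\operatorname{Ann}(A)\subset\bigwedge^3V^\vee$ [O3]. Since $g$ fixes $Z$ pointwise, each $[A]\in Z^\circ$ is self-dual. That is, there is a nondegenerate bilinear form $\phi$ on $V$ such that $\bigwedge^3\phi$ vanishes on $A\times A$.

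*A very general $[A]\in Z^\circ$ has trivial stabilizer.* The lattice $E_7(2)$ has no vector of square 10, so $X_A$ is smooth by the proof of Corollary 1.1. We use three standard facts (see [DMo, Appendix A]): the stabilizer of $A$ lifts to polarized automorphisms of $X_A$; these act faithfully on $\Lambda$, through $\widetilde O(\Lambda)$; and the covering involution acts as $-1$.

An element of the stabilizer thus has a lift acting trivially on $T$, because the only Hodge isometries of $T$ are $\pm1$. Its extension to $\widetilde\Lambda$ is trivial on $N'^\perp$, hence on $N'^*/N'$, and hence on $N/2N$. An isometry of $E_7$ that is trivial modulo 2 is $\pm1$. The sign $-1$ would give $g$, which is not in $\widetilde O(\Lambda)$. So the element is trivial.

For such $A$, the form $\phi$ is therefore unique up to a scalar. Its transpose has the same property, so $\phi$ is symmetric or skew. Define an operator $*$ on $\bigwedge^3V$ by $(\bigwedge^3\phi)(\alpha,\beta)=\alpha\wedge*\beta$. The condition on $A$ says that $*A=A$.

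If $\phi$ is symmetric, the two eigenspaces of $*$ are complementary Lagrangians. Then $A$ is determined by its intersection with one of them, so it depends on at most 25 parameters. Stabilizers are finite, so these $A$ give a locus of dimension at most $25-\dim\mathrm{SO}_6=10$ in $\mathfrak M^\circ$. Hence $\phi$ is skew at a very general point of $Z^\circ$.

If $\phi$ is skew, the eigenspaces of $*$ are $\bigwedge^3_0V$ and $V$, and $*A=A$ means that $A$ is split for $\phi$. For fixed $\phi$, these Lagrangians form the variety $\mathrm{LG}(7,14)\times\mathrm{LG}(3,6)$. So the split locus in $\mathfrak M^\circ$ is irreducible of dimension at most
$$28+6-\dim\mathrm{Sp}_6=13 .$$
It is also closed. Indeed, $\mathrm{PGL}(V)$ acts properly on the stable locus, so the variety of pairs $(A,[\phi])$ is proper over $\mathrm{LG}\setminus\Sigma$, and skewness is a closed condition. The split locus contains the very general points of $Z^\circ$, so it equals $Z^\circ$. ∎
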